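\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper, margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Dy}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bk}{\mathbf k}
\newcommand{\Pb}{P_{\rm bulk}}
\newcommand{\Pint}{P_{\rm int}}
\newcommand{\tW}{\widetilde W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

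\title[Asymptotic Stability of Edge Waves]{Asymptotic Stability of Edge Waves for the Cubic Dirac Equation with a Domain Wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The two-dimensional cubic Dirac (Soler) equation with a bounded domain wall has exact solutions of arbitrary size and shape which travel along the wall on its topologically protected branch. We prove that these edge waves are asymptotically stable. A small localized perturbation gives a global solution, which converges to a nearby edge wave at the sharp rate $t^{-1/2}$. The radiation splits into a free bulk wave and internal modes whose amplitudes evolve in logarithmic time. The wall may have any finite number of internal modes, and a threshold resonance. Our only spectral assumption is that no internal frequency is the sum of two internal frequencies.
\end{abstract}
\maketitle

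\section{Introduction}

Let $\psi(t,x,y)\in\C^2$ solve the cubic Dirac equation in the plane, with a mass that changes sign across a line:
\begin{subequations}\label{eq:NLD}
\begin{equation}
i\partial_t\psi=D\psi+\kappa\,(\psi^*\sigma_1\psi)\,\sigma_1\psi\,,\qquad \kappa\in\R\,,
\end{equation}
where
\begin{equation}
D\equiv-i\sigma_3\partial_x+\Dy\,,\qquad \Dy\equiv\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad A\equiv\partial_y+m(y)\,.
\end{equation}
\end{subequations}
The function $m$ is a bounded domain wall: $m(y)\to\pm m_\infty$ as $y\to\pm\infty$, with $0<m_\infty<\infty$. Conjugation by $(\sigma_1+\sigma_3)/\sqrt2$ turns $D$ into the familiar operator $-i\sigma_1\partial_x-i\sigma_2\partial_y+m(y)\sigma_3$. The cubic term is the Lorentz invariant interaction of Soler \cite{Soler}, which in two dimensions coincides with that of Thirring.

The kernel of $\Dy$ is spanned by the zero mode of Jackiw and Rebbi \cite{JR}, $\Phi_0\equiv(0,\phi_0)^\top$, where $\phi_0(y)$ is the $L^2$-normalized positive multiple of $\exp(-\int_0^ym)$. It generates the {\em edge waves}
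\begin{equation}\label{eq:edge}
\psi_f(t,x,y)\equiv f(t+x)\,\Phi_0(y)\,,\qquad f:\R\to\C\,,
\end{equation}
which move along the wall in one direction without changing shape. Since $\psi_f^*\sigma_1\psi_f=0$, they solve \eqref{eq:NLD} for every $\kappa$ and every profile $f$.

In this work we ask whether this transport survives for all time once the wave is perturbed and the nonlinearity begins to act. {\em We show that it does, however large the edge wave is, and we describe the radiation that is left behind.}

\subsection{Motivation: Nonlinear edge transport}

The operator $D$ models an interface between two topological insulators, and the branch \eqref{eq:edge} carries the quantized current predicted by the bulk-edge correspondence \cite{Bal}. The robustness of this current has been studied extensively for linear equations. Wave packets follow curved walls for long times \cite{BBDFLW}, there is a scattering theory for perturbed walls \cite{ChenBal}, and there are reflectionless edge states at corners \cite{Drouot}. Erdo\u{g}an, Kraisler and Sagiv \cite{EKS} recently proved dispersive estimates for $D$ on the complement of the protected branch, and named the stability of nonlinear waves among the uses of such estimates.

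An index does not decide nonlinear stability. For the Kerr nonlinearity of photonics, for example, asymptotic and numerical studies find that edge pulses steepen and break \cite{SSSAL}; see also \cite{SSLK}. We know of no earlier theorem on the global dynamics of a two-dimensional nonlinear Dirac equation with a domain wall, even for small data.

Much more is known when the mass is constant. In two dimensions small solutions scatter \cite{BH,BC}, and so do certain classes of large solutions; see \cite{CH,DLZ,CHN} for results of this kind in two or three dimensions. The use of a vanishing scalar density to produce large solutions goes back to \cite{CG}. In one dimension the cubic term is long-range, and Candy and Lindblad \cite{CL} proved scattering with a logarithmic phase correction. All of these solutions disperse, whereas \eqref{eq:edge} does not. The stability of large traveling waves has been studied for wave equations with the null condition \cite{AZ,CS}, where the perturbation has no massive components.

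\subsection{Results and Strategy}

Besides $0$, the transverse operator $\Dy$ has finitely many eigenvalues $\pm\omega_1,\dots,\pm\omega_n$ in the gap $(-m_\infty,m_\infty)$. We call their eigenfunctions {\em internal modes}. The linear flow thus has three components: the protected branch, which does not decay; the internal branches, which decay like $t^{-1/2}$; and the bulk, which decays like $t^{-1}$ \cite{EKS}. We call the wall {\em non-resonant} if $\omega_j+\omega_k\ne\omega_l$ for all $1\le j,k,l\le n$. Each excluded relation has codimension one; see Remark~\ref{rmk:examples}.

\begin{theorem}[Informal formulation of Theorem~\ref{thm:stab}]
Let the wall be non-resonant and let $f$ be any Schwartz function. If $\psi(0)-\psi_f(0)$ has size $\eps\ll1$ in a weighted Sobolev space, then $\psi$ exists for all $t\ge0$, and there is a profile $f_\infty$ such that
\[
\|\psi(t)-\psi_{f_\infty}(t)\|_{L^\infty_xH^1_y}\les\eps\la t\ra^{-1/2}\,.
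\]
The profile $f_\infty$ differs by $O(\eps^2)$ from the zero-mode component of $\psi(0)$. The rate is attained unless $\psi(0)$ is itself an edge wave.
\end{theorem}

In particular the convergence is uniform on $\R^2$. No Fermi Golden Rule is assumed, and a resonance at the thresholds $\pm m_\infty$ is allowed.

\begin{theorem}[Informal formulation of Theorem~\ref{thm:scatt}]
As $t\to\infty$,
\[
\psi(t)=\psi_{f_\infty}(t)+\psi_{\rm int}(t)+e^{-itD}\psi_++o_{L^2}(1)\,.
\]
Here $\psi_+$ lies in the bulk subspace, and $\psi_{\rm int}$ is an explicit superposition of internal modes. Along each ray $x/t={\rm const}$, their amplitudes solve a finite-dimensional ODE in the variable $\log t$.
\end{theorem}

For resonant walls we prove stability up to times $\exp(c\eps^{-4})$; see Theorem~\ref{thm:res}. We do not know what happens afterwards. Unbounded walls and the Kerr nonlinearity are also outside the scope of this paper.

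The estimates of \cite{EKS} cannot simply be iterated in Duhamel's formula. The background is large and does not decay, and for the internal modes the cubic term is long-range. Our proof rests on three observations.

{\bf The perturbation crosses the edge wave only once.} Linearization at $\psi_f$ produces a large potential, but it acts only on the upper component of the spinor, whose characteristics are transversal to the wave. A bounded weight in $t+x$, of the kind introduced by Alinhac \cite{Alinhac}, absorbs it in all energy estimates.

{\bf Charge is almost conserved along each ray.} In hyperbolic coordinates for $(t,x)$, equation \eqref{eq:NLD} becomes a family of one-dimensional Dirac equations in $y$, one for each ray, coupled by a transport term. Off the zero mode, a transformation of Foldy--Wouthuysen type \cite{FW} makes this coupling integrable in time. Conservation of charge for the one-dimensional equation then bounds all the internal modes together, however they interact. The bulk is controlled on each ray by the one-dimensional estimate of \cite{EKS}. We need only its unweighted form, so threshold resonances do no harm.

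{\bf The zero mode carries little charge between rays.} It is the only component that moves across them, and it is forced by products of three internal modes. For a non-resonant wall this forcing oscillates, and a normal form \cite{Shatah} removes it. This is the only use of non-resonance.

We take the hyperbolic variables, and the division into an exterior and an interior region, from \cite{CL}, which builds on \cite{K85,K93,Delort,LS}. The description of the asymptotics by a resonant system is in the spirit of \cite{HPTV}.

\subsection{Structure of the paper}
Sec.~\ref{sec:not} fixes notation. Sec.~\ref{sec:setup} states the hypotheses, recalls the linear theory and derives the equation for the perturbation. We estimate the solution outside and near the light cone in Sec.~\ref{sec:ext}, and inside it in Sec.~\ref{sec:int}. The main theorems are stated in full and proved in Sec.~\ref{sec:main}. The auxiliary Sec.~\ref{sec:str} contains a standard Strichartz bound.

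\section{Notation and conventions}\label{sec:not}
\begin{itemize}
\item The Pauli matrices are $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_2=\left(\begin{smallmatrix}0&-i\\i&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.
\item $\la\cdot,\cdot\ra$ and $\|\cdot\|$ are the inner product and norm of $L^2(\R_y)$. The inner product is antilinear in its first argument. Also, $\la x\ra=(1+x^2)^{1/2}$.
\item Constants implicit in $\les$, $\simeq$ and $O(\cdot)$ depend only on $m$, $\kappa$ and $f$. We fix $N\equiv24$ and $\delta\equiv10^{-3}$, and make no attempt to minimize the regularity.
\item The null coordinates are $\xi\equiv t+x$ and $\eta\equiv t-x$, so that $2\partial_\xi=\partial_t+\partial_x$ and $2\partial_\eta=\partial_t-\partial_x$. The boost is $\Omega\equiv t\partial_x+x\partial_t=\xi\partial_\xi-\eta\partial_\eta$.
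\item For $|x|<t$, the hyperbolic coordinates $(s,\theta)$ and $\rho$ are defined by
\[
\xi=e^{s+\theta}\,,\qquad\eta=e^{s-\theta}\,,\qquad\rho=e^s\,.
\]
Thus $t=\rho\cosh\theta$, $x=\rho\sinh\theta$ and $\partial_\theta=\Omega$. To a spinor $H(s,\theta,y)$ we associate
\[
(\cT H)(t,x,y)\equiv\rho^{-1/2}e^{\theta\sigma_3/2}H=(\eta^{-1/2}H_1,\ \xi^{-1/2}H_2)^\top\,,
\]
extended by zero to $|x|\ge t$. At fixed $t$ we have $dx=\rho\,d\theta/\cosh\theta$, and hence
\begin{equation}\label{eq:T}
\|\cT H(t)\|^2_{L^2(\R^2)}\le2\int_\R\big\|H\big(\log(t/\cosh\theta),\theta\big)\big\|^2\,d\theta\,.
\end{equation}
\item On a strip $I\times\R$ with $|I|\ge1$ we use the Sobolev and interpolation inequalities, the product estimate $\|h_1h_2\|_{H^N}\les\|h_1\|_{L^\infty}\|h_2\|_{H^N}+\|h_1\|_{H^N}\|h_2\|_{L^\infty}$, and the fact that the $H^N$ norm is controlled by the unmixed derivatives. The constants do not depend on $I$, as one sees by extending across the boundary by reflection.
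\end{itemize}

\section{The transverse operator and the perturbation equation}\label{sec:setup}

\subsection{Spectrum}
The following is assumed throughout.
\begin{hyp}\label{hyp:wall}
The function $m$ is real, smooth, and bounded together with all its derivatives. It tends to $\pm m_\infty$ as $y\to\pm\infty$, and $\la y\ra^2(|m^2-m_\infty^2|+|m'|)\in L^1(\R)$.
\end{hyp}
A constant unitary matrix conjugates $\Dy$ to the operator $-i\sigma_3\partial_y+m\sigma_1$ of \cite{EKS}. We quote the following from that paper.
\begin{theorem}[{\cite[Theorems 4.1 and 4.5]{EKS}}]\label{thm:EKS}
The spectrum of $\Dy$ consists of the absolutely continuous part $\R\setminus(-m_\infty,m_\infty)$ and finitely many simple eigenvalues in $(-m_\infty,m_\infty)$, one of which is $0$. If $\Pb$ is the projection onto the absolutely continuous subspace, then
\begin{equation}\label{eq:disp}
\big\|e^{-it\Dy}\la\Dy\ra^{-2}\Pb\big\|_{L^1_y\to L^\infty_y}\les\la t\ra^{-1/2}\,.
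\end{equation}
\end{theorem}
Since $\sigma_3\Dy=-\Dy\sigma_3$, the spectrum is symmetric. Let $0<\omega_1<\dots<\omega_n$ be the positive eigenvalues, where $n=0$ is allowed. Put $J\equiv\{\pm1,\dots,\pm n\}$ and $\omega_{-j}\equiv-\omega_j$. We choose real normalized eigenfunctions $\Phi_j$ with $\Phi_{-j}=\sigma_3\Phi_j$ for $j\in J$. They decay exponentially together with their derivatives, as does $\Phi_0$.

Let $P_0$ and $\Pint$ be the projections onto $\Phi_0$ and onto ${\rm span}\{\Phi_j\}_{j\in J}$, and put $P_\perp\equiv I-P_0=\Pint+\Pb$. We write $h_\perp\equiv P_\perp h$. All of these projections are functions of $\Dy^2={\rm diag}(AA^*,A^*A)$. They therefore commute with $\sigma_3$, and also with $D$ when they act on functions of $(x,y)$. By elliptic regularity $\|h\|_{H^k_y}\simeq\|\la\Dy\ra^kh\|$. Hence the projections are bounded on $H^k_y$, and $\Dy^{-1}P_\perp$ maps $H^k_y$ to $H^{k+1}_y$. In components,
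\begin{equation}\label{eq:gap}
P_\perp(u,v)^\top=(u,v_\perp)^\top\,,\qquad\|u\|_{H^k_y}\les\|A^*u\|_{H^k_y}\,,\qquad\|v_\perp\|_{H^k_y}\les\|Av\|_{H^k_y}\,,
\end{equation}
where $v_\perp\equiv v-\la\phi_0,v\ra\phi_0$.

For $\bk=(k_1,k_2,k_3)\in J^3$, $a\in\C^J$ and $j\in J\cup\{0\}$, we define
\begin{gather*}
\omega_\bk\equiv\omega_{k_1}-\omega_{k_2}+\omega_{k_3}\,,\qquad a^\bk\equiv a_{k_1}\overline{a_{k_2}}a_{k_3}\,,\\
\Gamma_{j\bk}\equiv\kappa\int_\R(\Phi_j^\top\sigma_1\Phi_{k_1})(\Phi_{k_2}^\top\sigma_1\Phi_{k_3})\,dy\,.
\end{gather*}
\begin{hyp}[Non-resonance]\label{hyp:nr}
We have $\omega_j+\omega_k\ne\omega_l$ for all $1\le j,k,l\le n$. Equivalently, $\omega_\bk\ne0$ for all $\bk\in J^3$.
\end{hyp}
\begin{rmk}\label{rmk:examples}
Hypothesis~\ref{hyp:nr} is automatic if $n\le1$ or $2\omega_1\ge m_\infty$. For $m=\ell\tanh y$ one has $\omega_j^2=j(2\ell-j)$ with $1\le j<\ell$, so it holds for all $0<\ell\le7$. In general, the derivative of $\omega_j$ in a direction $\dot m\in C_c^\infty$ is $\int\dot m\,\Phi_j^\top\sigma_1\Phi_j\,dy$. The $n$ densities $\Phi_j^\top\sigma_1\Phi_j$ have distinct exponential decay rates and are therefore linearly independent. Thus each of the finitely many excluded relations is a condition of codimension one on $m$.
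\end{rmk}

\subsection{The perturbation equation}\label{sec:pert}
Fix a Schwartz function $f$. Let $\psi(0)=\psi_f(0)+w_0$, where $w_0$ is a Schwartz function, and put
\begin{equation}\label{eq:eps}
\eps\equiv\|\la x\ra^{30}w_0\|_{H^{50}(\R^2)}\,,\qquad f_1(x)\equiv\la\Phi_0,w_0(x,\cdot)\ra\,.
\end{equation}
We write $\psi=\psi_f+w$, $w=(u,v)^\top$, $g\equiv f(\xi)\phi_0(y)$ and $\cL\equiv i\partial_t-D$. Then \eqref{eq:NLD} becomes $\cL w=F$, that is,
\begin{equation}\label{eq:uv}
2i\partial_\xi u-Av=F_1\equiv\kappa q\,(g+v)\,,\qquad2i\partial_\eta v-A^*u=F_2\equiv\kappa q\,u\,,
\end{equation}
with $q\equiv2\re\big(\bar u(g+v)\big)$. Every monomial of $F_1$ contains exactly one factor $u$ or $\bar u$, and every monomial of $F_2$ contains exactly two. Since $A\phi_0=0$, the zero-mode amplitude $b\equiv\la\phi_0,v\ra$ satisfies
\begin{equation}\label{eq:b}
2i\partial_\eta b=\la\phi_0,F_2\ra\,,\qquad b|_{t=0}=f_1\,.
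\end{equation}
For any solution of $\cL w=F$, the self-adjointness of $\Dy$ gives
\begin{equation}\label{eq:current}
(\partial_t+\partial_x)\|u\|^2+(\partial_t-\partial_x)\|v\|^2=2\im\la w,F\ra\,.
\end{equation}
The operator $\cL$ commutes with $\partial_t$, $\partial_x$, $\Dy^2$ and $P_\perp$, and
\begin{equation}\label{eq:boost}
\cL\,(\Omega-\tfrac12\sigma_3)=(\Omega+\tfrac12\sigma_3)\,\cL\,.
\end{equation}

To avoid a local existence theory on curved slices, we multiply the nonlinearity in \eqref{eq:NLD} by a smooth cutoff which equals one for $|\psi|\le\|\psi_f\|_{L^\infty}+2$. The new nonlinearity belongs to $C_c^\infty(\C^2)$, so the $H^1$ norm of a solution grows at most exponentially. The inequality $\|\nabla\psi\|_{L^4}^2\les\|\psi\|_{H^1}\|\psi\|_{H^2}$ and Gronwall's lemma keep the $H^2$ norm finite, and higher and weighted norms follow in the usual way. The truncated equation thus has a global solution which is smooth in $t$ with values in the Schwartz class. {\em From now on $\psi$ denotes this solution.} Equation \eqref{eq:uv} holds near every point where $|w|\le1$, and each of our bootstrap assumptions implies this bound. Once it is proved for $0\le t\le T$, the function $\psi$ is the unique solution of \eqref{eq:NLD} in $C([0,T];H^2)$.

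\section{Estimates in the exterior region}\label{sec:ext}

In this section we work in
\[
\cE\equiv\{(t,x):t\ge0\,,\ \min(\xi,\eta)\le3\}\,,\qquad\cE^\pm\equiv\cE\cap\{\pm x\ge0\}\,,
\]
with time slices $\cE_t$ and weights
\[
r\equiv4-\min(\xi,\eta)=4+|x|-t\ge1\,,\qquad\tau\equiv1+t+|x|\,.
\]
The {\em good component} of $w$ is $w_{\rm g}\equiv v$ in $\cE^+$ and $w_{\rm g}\equiv u$ in $\cE^-$. Let $Z^I$ range over the products of $|I|$ fields from $\{\partial_t,\partial_x,\Omega\}$, and put
\[
|h|_k^2(t,x)\equiv\sum_{|I|\le k}\|Z^Ih(t,x,\cdot)\|_{H^N_y}^2\,.
\]
Since $H^N_y$ is an algebra, $|h_1h_2|_k\les\sum_{k_1+k_2\le k}|h_1|_{k_1}|h_2|_{k_2}$. Since $\Omega g=\xi f'(\xi)\phi_0$, we have $|g|_{N+2}\les\la\xi\ra^{-2}$. Solving $\Omega=\xi\partial_\xi-\eta\partial_\eta$ for the derivative with the larger coefficient gives
\begin{equation}\label{eq:trade}
|\partial_\xi h|_k\les\frac r\tau|h|_{k+1}\quad\text{in }\cE^+\,,\qquad|\partial_\eta h|_k\les\frac r\tau|h|_{k+1}\quad\text{in }\cE^-\,.
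\end{equation}
Here we also used that $[\Omega,\partial_\xi]=-\partial_\xi$ and $[\Omega,\partial_\eta]=\partial_\eta$.

\begin{proposition}\label{prop:ext}
If $\eps$ is small enough, then in $\cE$
\begin{gather}
|w|_{N+1}\les\eps r^{-3}\,,\label{eq:ext1}\\
|w_{\rm g}|_N\les\eps\tau^{-1}\,,\qquad|w_\perp|_{N-1}\les\eps r^{-2}\tau^{-1}\,,\label{eq:ext2}\\
|b-f_1(\xi)|\les\eps^2\la\xi\ra^{-2}\,,\qquad|f_1(\xi)|\les\eps\la\xi\ra^{-3}\,.\label{eq:ext3}
\end{gather}
\end{proposition}
\begin{proof}
{\em Step 1: Energy.} Define
\begin{multline*}
X(T)^2\equiv\sup_{t\le T}\big\|r^3|w|_{N+2}\big\|^2_{L^2(\cE_t)}\\
+\int_0^T\Big(\big\|r^3\la\xi\ra^{-1}|u|_{N+2}\big\|^2_{L^2(\cE_t)}+\big\|r^{5/2}|w_{\rm g}|_{N+2}\big\|^2_{L^2(\cE_t)}\Big)dt\,.
\end{multline*}
This function is continuous. Using \eqref{eq:uv} to express the time derivatives at $t=0$, we get $X(0)\les\eps$. For each of the three weights $p$ in $X$, Sobolev's inequality on the half-lines $\cE_t\cap\{\pm x\ge0\}$ gives
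\begin{equation}\label{eq:sob}
\big\|p|h|_k\big\|_{L^\infty_x}\les\big\|p|h|_{k+1}\big\|_{L^2_x}\,.
\end{equation}
In particular $|w|\le1$ in $\cE\cap\{t\le T\}$ as long as $X(T)$ is small.

Apply $\la\Dy\ra^NZ^I$ to $w$ for $|I|\le N+2$, with $\Omega$ replaced by $\Omega-\frac12\sigma_3$. Let $e_u$ and $e_v$ be the sums of the squared $L^2_y$ norms of the upper and of the lower components. All the operators applied are diagonal, so $e_u\simeq|u|^2_{N+2}$ and $e_v\simeq|v|^2_{N+2}$. By \eqref{eq:current} and \eqref{eq:boost},
\[
(\partial_t+\partial_x)e_u+(\partial_t-\partial_x)e_v=\cR\,,\qquad|\cR|\les|u|_{N+2}|F_1|_{N+2}+|v|_{N+2}|F_2|_{N+2}\,.
\]
Each term on the right contains exactly two factors $u$. Therefore
\[
|\cR|\le C_0\la\xi\ra^{-2}e_u+C(\cR_3+\cR_4)\,.
\]
Here $\cR_3$ is a sum of terms $\la\xi\ra^{-2}|u|_{k_1}|u|_{k_2}|v|_{k_3}$, and $\cR_4$ is a sum of terms $|u|_{k_1}|u|_{k_2}|v|_{k_3}|v|_{k_4}$. In every term all $k_i\le N+2$, and at most two of the $k_i$ exceed $N$.

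Multiply the identity by $p\equiv r^6e^{-C_0\arctan\xi}\simeq r^6$, which satisfies
\[
(\partial_t+\partial_x)p=-\big(2C_0\la\xi\ra^{-2}+12r^{-1}\mathbf 1_{x<0}\big)p\,,\qquad(\partial_t-\partial_x)p=-12r^{-1}\mathbf 1_{x>0}\,p\,,
\]
and integrate over $\cE\cap\{t\le T\}$. The flux through the null part of the boundary is outgoing, and we drop it. The term $2C_0\la\xi\ra^{-2}pe_u$ absorbs the first term in the bound for $\cR$, with half of it to spare. Hence
\[
X(T)^2\les\eps^2+\int_0^T\!\!\int_{\cE_t}r^6(\cR_3+\cR_4)\,dx\,dt\,.
\]
On each half-line we put two factors in $L^2_x$, and estimate the others, which have order at most $N$, by \eqref{eq:sob}. In $\cR_3$ we give the two factors $u$ the weight $r^3\la\xi\ra^{-1}$ and place them in $L^2_t$. Each term of $\cR_4$ has two good factors, which we give the weight $r^{5/2}$ and place in $L^2_t$. All remaining factors go in $L^\infty_t$. We obtain $X^2\les\eps^2+X^3+X^4$. By continuity $X(T)\les\eps$ for all $T$, and \eqref{eq:sob} yields \eqref{eq:ext1}.

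{\em Step 2: Decay.} We now read \eqref{eq:uv} as an elliptic system in $y$. The function $A^*u$ is orthogonal to $\phi_0$, so $A^*u=2i\partial_\eta v_\perp-(F_2)_\perp$. For $k\le N$, \eqref{eq:ext1} gives $|F_2|_k\les\eps|u|_k$ and $|F_1|_k\les|u|_k(|g|_k+|v|_k)$. By \eqref{eq:gap}, after absorbing $F_2$,
\begin{equation}\label{eq:ell}
|u|_k\les|\partial_\eta v_\perp|_k\,,\qquad|v_\perp|_k\les|\partial_\xi u|_k+|u|_k\big(|g|_k+|v|_k\big)\,.
\end{equation}
In $\cE^-$, the first inequality, \eqref{eq:trade} and \eqref{eq:ext1} give $|u|_N\les\eps r^{-2}\tau^{-1}$. The second then gives $|v_\perp|_{N-1}\les|u|_N$. This proves \eqref{eq:ext2} in $\cE^-$.

In $\cE^+$ we have $\tau=1+\xi$ and $r=4-\eta$. Fix $\xi\ge0$, and let $M$ be the maximum of $|v|_N$ on the corresponding null segment of $\cE^+$. On this segment, the second inequality in \eqref{eq:ell} and \eqref{eq:trade} give
\begin{equation}\label{eq:vperp}
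|v_\perp|_N\les\eps r^{-2}\tau^{-1}+\eps r^{-3}M\,.
\end{equation}
For $|I|\le N$, \eqref{eq:b} gives $|\partial_\eta Z^Ib|\les|F_2|_N\les\eps^2r^{-6}(\tau^{-1}+M)$. At $t=0$ we have $|Z^Ib|\les\eps r^{-3}\le\eps\tau^{-1}$. Integrating in $\eta$ and adding \eqref{eq:vperp}, we find $M\les\eps\tau^{-1}+\eps M$, and so $M\les\eps\tau^{-1}$. Now \eqref{eq:vperp} gives $|v_\perp|_N\les\eps r^{-2}\tau^{-1}$, and \eqref{eq:ell} gives $|u|_{N-1}\les|v_\perp|_N$. This proves \eqref{eq:ext2} in $\cE^+$.

{\em Step 3: The zero mode.} By \eqref{eq:b} and \eqref{eq:ext2},
\begin{equation}\label{eq:bext}
|\partial_\eta b|\les\eps^2r^{-4}\tau^{-2}\qquad\text{in }\cE\,.
\end{equation}
Integrate from $t=0$ along a line of constant $\xi$. In $\cE^+$ we have $(r,\tau)=(4-\eta,1+\xi)$, and in $\cE^-$ we have $(r,\tau)=(4-\xi,1+\eta)$. Each part of the line thus contributes $O(\eps^2\la\xi\ra^{-2})$. The bound on $f_1$ is \eqref{eq:ext1} at $t=0$.
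\end{proof}

\section{Estimates in the interior region}\label{sec:int}

\subsection{Hyperbolic variables}
Let
\[
\cI\equiv\{s\ge1\,,\ |\theta|\le s\}\,,\qquad\cI_S\equiv\cI\cap\{s\le S\}\,,\qquad\Sigma_s\equiv(-s,s)_\theta\times\R_y\,.
\]
In $\cI$ we have $\xi,\eta\ge1$. The sets $\cE$ and $\cI$ cover $\{t\ge0\}$, and $\partial\cI\subset\cE$ because $e<3$. The ray with parameter $\theta$ enters $\cI$ at $s_0(\theta)\equiv\max(1,|\theta|)$.

Since $\partial_s+\partial_\theta=2\xi\partial_\xi$ and $\partial_s-\partial_\theta=2\eta\partial_\eta$, every spinor $H$ satisfies
\begin{equation}\label{eq:conf}
\cL\,\cT H=\rho^{-3/2}e^{-\theta\sigma_3/2}\big(i\partial_s+i\sigma_3\partial_\theta-e^s\Dy\big)H\,.
\end{equation}
Write $w=\cT W$ and $\psi=\cT\Psi$. Thus
\[
W=(U,V)^\top=(\eta^{1/2}u,\xi^{1/2}v)^\top\,,\qquad\Psi=W_\perp+\beta\Phi_0\,,\qquad\beta\equiv\xi^{1/2}(f(\xi)+b)\,.
\]
With $G\equiv\xi^{1/2}g$, equation \eqref{eq:uv} becomes
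\begin{equation}\label{eq:W}
i(\partial_s+\sigma_3\partial_\theta)W=e^s\Dy W+\cN\,,\qquad\cN\equiv\kappa Q\sigma_1\Psi\,,\qquad Q\equiv\Psi^*\sigma_1\Psi=2\re\big(\bar U(G+V)\big)\,.
\end{equation}
All derivatives of $G$ in $\theta$ are $O(\xi^{-1})$ in every space $H^k_y$. We measure $W_\perp$ on each ray by
\[
\nu(s,\theta)\equiv\|W_\perp\|_{H^1_y}\,,\qquad\mu(s,\theta)\equiv\sum_{l+k\le3}\|\partial_\theta^lW_\perp\|_{H^k_y}\,.
\]
On $\partial\cI$ we have $\tau\simeq e^{2|\theta|}$, so \eqref{eq:ext2} gives
\begin{equation}\label{eq:bdry}
\mu(s_0(\theta),\theta)\les\tau^{1/2}|w_\perp|_3\les\eps e^{-|\theta|}\,.
\end{equation}

The goal of this section is the following estimate.
\begin{proposition}\label{prop:int}
Assume Hypothesis~\ref{hyp:nr}. If $\eps$ is small enough, then in $\cI$
\[
\nu\les\eps e^{-|\theta|}\,,\qquad|b-f_1(\xi)|\les\eps^2\xi^{-3/5}\,.
\]
\end{proposition}
We use a continuity argument. Let $\eps_1\equiv C_*\eps$, where $C_*\ge1$ will be chosen at the end, and assume that for some $S\ge1$
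\begin{equation}\label{eq:boot}
\nu\le\eps_1e^{-|\theta|}\,,\qquad\xi^{1/2}|b|\le\eps_1\qquad\text{in }\cI_S\,.
\end{equation}
For large $C_*$ this holds with $S=1$, by Proposition~\ref{prop:ext}. We take $\eps$ so small, depending on $C_*$, that $\eps_1$ is small and $\eps_1^2\le\eps$. Until the end of this section all statements refer to $\cI_S$, and {\em the implicit constants do not depend on $S$ or $C_*$.} Note that \eqref{eq:boot} implies $|w|\le|W|\les\eps_1$ and $|\beta|\les1$.

\subsection{Slow growth of the energy}
\begin{lemma}\label{lem:energy}
We have $\|W(s)\|_{H^N(\Sigma_s)}\les\eps e^{\delta s}$. Consequently,
\begin{equation}\label{eq:mu1}
\mu\les\eps e^{\delta s}\,,\qquad\sum_{l+k\le3}\|\partial_\theta^l\Psi\|_{H^k_y}\les e^{\delta s}\,.
\end{equation}
\end{lemma}
\begin{proof}
The diagonal operators $\partial_\theta^l\Dy^{2k}$ commute with the linear part of \eqref{eq:W}. Let $e_U$ and $e_V$ be the sums, over $l+2k\le N$, of the squared $L^2_y$ norms of the upper and of the lower components of $\partial_\theta^l\Dy^{2k}W$. Then
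\[
(\partial_s+\partial_\theta)e_U+(\partial_s-\partial_\theta)e_V=2\sum_{l+2k\le N}\im\la\partial_\theta^l\Dy^{2k}W,\partial_\theta^l\Dy^{2k}\cN\ra\,.
\]
The part of $\cN$ which is linear in $W$ is $(2\kappa\re(\bar UG)G,0)^\top$. Since $e_U\simeq\sum_{l+2k\le N}\|\partial_\theta^lU\|^2_{H^{2k}_y}$, this part contributes at most $C_1\xi^{-1}e_U$ to the right-hand side. The rest of $\cN$ is at least quadratic in $W$. By the product estimate, its $H^N(\Sigma_s)$ norm is $O(\eps_1\|W\|_{H^N(\Sigma_s)})$.

Put $p\equiv e^{C_1/\xi}\simeq1$, so that $(\partial_s+\partial_\theta)p=-2C_1\xi^{-1}p$ and $(\partial_s-\partial_\theta)p=0$. Let
\[
E(s)\equiv\int_{-s}^sp\,(e_U+e_V)\,d\theta\simeq\|W(s)\|^2_{H^N(\Sigma_s)}\,.
\]
The derivative of the weight absorbs the linear contribution, and we obtain
\[
E'(s)\le C\eps_1E(s)+2(pe_V)|_{\theta=s}+2(pe_U)|_{\theta=-s}\,.
\]
Both boundary terms involve only the good component. By \eqref{eq:ext2} they are $O(\tau|w_{\rm g}|_N^2)=O(\eps^2e^{-2s})$. Also $E(1)\les\eps^2$, by \eqref{eq:ext1}. Gronwall's lemma gives $E(s)\les\eps^2e^{C\eps_1s}\le\eps^2e^{2\delta s}$. Sobolev's inequality in $\theta$ then gives \eqref{eq:mu1}.
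\end{proof}

\subsection{Decoupling of the rays}
Let $K\equiv\frac i2\sigma_3\Dy^{-1}P_\perp$. This operator maps $L^2_y$ to $H^1_y$ and commutes with $\Pb$ and $P_\perp$. Since $\sigma_3$ anticommutes with $\Dy$,
\begin{equation}\label{eq:K}
K\Dy-\Dy K=i\sigma_3P_\perp\,.
\end{equation}
Define
\[
\tW\equiv W_\perp+e^{-s}K\partial_\theta W_\perp\,,\qquad R\equiv K\partial_\theta\big(\cN-iW_\perp-i\sigma_3\partial_\theta W_\perp\big)\,.
\]
\begin{lemma}\label{lem:nf}
We have
\begin{equation}\label{eq:tW}
i\partial_s\tW=e^s\Dy\tW+P_\perp\cN+e^{-s}R\,,
\end{equation}
and, for $l=0,1$,
\begin{equation}\label{eq:errors}
\|\partial_\theta^l(\tW-W_\perp)\|_{H^1_y}\les e^{-s}\mu\,,\qquad\|\partial_\theta^l\cN\|_{W^{2,1}_y}+\|\partial_\theta^lR\|_{H^1_y}\les e^{2\delta s}\mu\,.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:W}, $i\partial_sW_\perp=e^s\Dy W_\perp-i\sigma_3\partial_\theta W_\perp+P_\perp\cN$. Therefore
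\[
i\partial_s\tW-e^s\Dy\tW=(K\Dy-\Dy K-i\sigma_3)\partial_\theta W_\perp+P_\perp\cN+e^{-s}R\,,
\]
and the first term on the right vanishes by \eqref{eq:K}. The first bound in \eqref{eq:errors} is immediate. For the second, each monomial of $\cN$ is a product of $U$ or $\bar U$ with two components of $\Psi$ or $\bar\Psi$, and $U$ is a component of $W_\perp$. We use \eqref{eq:mu1} and the inequalities
\[
\|h_1h_2h_3\|_{W^{2,1}_y}\les\prod_i\|h_i\|_{H^2_y}\,,\qquad\|h_1h_2h_3\|\les\prod_i\|h_i\|_{H^1_y}\,.
\]
They bound $\|\partial_\theta^l\cN\|_{W^{2,1}_y}$ and $\|\partial_\theta^{l+1}\cN\|$ by $Ce^{2\delta s}\mu$. The remaining terms of $\partial_\theta^lR$ involve at most three $\theta$-derivatives of $W_\perp$, measured in $L^2_y$.
\end{proof}

\subsection{The bulk}
Put $Y\equiv\Pb\tW$ and $z(s)\equiv\sup_{|\theta|\le s}\|\Pb W(s,\theta)\|_{L^\infty_y}$.
\begin{lemma}\label{lem:bulk}
For each $\theta$ and $l=0,1$, with all $\rho$-norms taken over $[e^{s_0(\theta)},e^S]$,
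\begin{equation}\label{eq:Y}
\|\partial_\theta^lY\|_{L^\infty_\rho H^1_y}+\|\partial_\theta^lY\|_{L^5_\rho L^\infty_y}\les\eps e^{-|\theta|}+\|\rho^{-1+2\delta}\mu\|_{L^{5/4}_\rho}\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:z}
\int_\sigma^Sz(s)\,ds\les\eps e^{-\sigma/5}\qquad\text{for }1\le\sigma\le S\,.
\end{equation}
\end{lemma}
\begin{proof}
In the variable $\rho=e^s$, equation \eqref{eq:tW} gives
\begin{equation}\label{eq:Yeq}
i\partial_\rho Y=\Dy Y+\Pb\big(\rho^{-1}\cN+\rho^{-2}R\big)\,.
\end{equation}
We apply Lemma~\ref{lem:str} below to this equation and to its $\theta$-derivative. The initial values are bounded by \eqref{eq:bdry}, and the source terms by \eqref{eq:errors}. H\"older's inequality gives $\|\rho^{-2+2\delta}\mu\|_{L^1_\rho}\les\|\rho^{-1+2\delta}\mu\|_{L^{5/4}_\rho}$, and \eqref{eq:Y} follows.

By \eqref{eq:mu1}, the right-hand side of \eqref{eq:Y} is $O(\eps e^{-(1/5-3\delta)|\theta|})$, which is integrable in $\theta$. By Sobolev's inequality in $\theta$ and \eqref{eq:errors},
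\[
z(s)\les\int_{-s}^s\big(\|Y\|_{L^\infty_y}+\|\partial_\theta Y\|_{L^\infty_y}\big)\,d\theta+\eps e^{-(1-\delta)s}\,.
\]
Minkowski's inequality now gives $\|z\|_{L^5_\rho}\les\eps$. Since $ds=d\rho/\rho$ and $\|\rho^{-1}\|_{L^{5/4}(e^\sigma,\infty)}\les e^{-\sigma/5}$, we obtain \eqref{eq:z}.
\end{proof}

\subsection{The zero mode}
Let $a_j\equiv\la\Phi_j,W\ra$ for $j\in J$, so that $W_\perp=\sum_ja_j\Phi_j+\Pb W$.
\begin{lemma}\label{lem:zero}
Under Hypothesis~\ref{hyp:nr}, we have $|b-f_1(\xi)|\les\eps_1^2\xi^{-3/5}$ and $|\beta|\les\xi^{-1/10}$.
\end{lemma}
\begin{proof}
Write $\partial_-\equiv\partial_s-\partial_\theta$ for the derivative along the lines of constant $\xi$. Projecting \eqref{eq:W} on $\Phi_0$ gives $i\partial_-\beta=\la\Phi_0,\cN\ra=\kappa\int\phi_0UQ\,dy$. Here $\phi_0U=\Phi_0^\top\sigma_1W_\perp$ and $Q=2\phi_0\re(\bar U\beta)+W_\perp^*\sigma_1W_\perp$. Therefore
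\begin{equation}\label{eq:beta}
i\partial_-\beta=\sum_{\bk\in J^3}\Gamma_{0\bk}\,a^\bk+O\big(\nu^2|\beta|+\nu^2z\big)\,.
\end{equation}
Projecting \eqref{eq:W} on $\Phi_j$ gives $i\partial_-a_j=\omega_je^sa_j+O(\mu)$. Hence, by \eqref{eq:mu1},
\[
i\partial_-a^\bk=\omega_\bk e^sa^\bk+O(\eps^3e^{3\delta s})\,.
\]
By Hypothesis~\ref{hyp:nr} we may define
\[
\widetilde\beta\equiv\beta-e^{-s}\sum_{\bk\in J^3}\frac{\Gamma_{0\bk}}{\omega_\bk}\,a^\bk\,.
\]
Then $|\widetilde\beta-\beta|\les\eps^3e^{-s/2}$ and $|\partial_-\widetilde\beta|\les\nu^2|\beta|+\nu^2z+\eps^3e^{-s/2}$.

Let $\beta_*\equiv\xi^{1/2}(f+f_1)(\xi)$. By \eqref{eq:ext3}, $|\beta_*|\les\xi^{-1}$. Since $\partial_-\beta_*=0$,
\[
|\partial_-(\widetilde\beta-\beta_*)|\les\nu^2|\widetilde\beta-\beta_*|+\nu^2\xi^{-1}+\eps_1^2z+\eps^3e^{-s/2}\,.
\]
Follow a line of constant $\xi$ from the point where it enters $\cI$. At that point $|\beta-\beta_*|\les\eps^2\xi^{-3/2}$, by \eqref{eq:ext3}. Along the line $\theta=\log\xi-s$, so \eqref{eq:boot} gives $\int\nu^2\,ds\les\eps_1^2$. Also $s\ge\frac12\log\xi$, so \eqref{eq:z} gives $\int z\,ds\les\eps\xi^{-1/10}$, and $\int e^{-s/2}ds\les\xi^{-1/4}$. Gronwall's lemma yields $|\beta-\beta_*|\les\eps_1^2\xi^{-1/10}$. This proves both claims, because $\beta-\beta_*=\xi^{1/2}(b-f_1)$.
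\end{proof}

\subsection{Charge along a ray}
\begin{lemma}\label{lem:charge}
Suppose that
\begin{equation}\label{eq:integ}
\sup_\theta\int_{s_0(\theta)}^S|\beta|\,(|\beta|+\nu)\,ds\les1\,.
\end{equation}
Then $\nu\les\eps e^{-|\theta|}$.
\end{lemma}
\begin{proof}
By \eqref{eq:tW}, $\frac12\partial_s\|\tW\|^2=\im\la\tW,\kappa Q\sigma_1\Psi+e^{-s}R\ra$. We insert $\Psi=\tW+(W_\perp-\tW)+\beta\Phi_0$. Since $Q$ is real,
\[
\im\la\tW,Q\sigma_1\tW\ra=0\,.
\]
This identity disposes of all the interactions among the internal modes. For the other terms we use $\|Q\|_{L^\infty_y}\les1$, $\|Q\|\les(|\beta|+\nu)\|W_\perp\|$ and \eqref{eq:errors}. We find
\[
\partial_s\|\tW\|\les|\beta|\,(|\beta|+\nu)\,\|\tW\|+e^{-(1-2\delta)s}\mu\,.
\]
By \eqref{eq:integ}, \eqref{eq:bdry}, \eqref{eq:errors} and Gronwall's lemma,
\begin{equation}\label{eq:L2}
\|W_\perp(s,\theta)\|\les\eps e^{-|\theta|}+e^{-s}\mu(s,\theta)+\int_{s_0(\theta)}^se^{-(1-2\delta)s'}\mu(s',\theta)\,ds'\,.
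\end{equation}

We use \eqref{eq:L2} twice. First, \eqref{eq:mu1} and $s\ge|\theta|$ give $\|W_\perp\|\les\eps e^{-(1-3\delta)|\theta|}$. Let $I\subset[-s,s]$ be a unit interval containing $\theta$. Interpolating with Lemma~\ref{lem:energy}, and recalling that $N=24$, we get
\begin{equation}\label{eq:mu2}
\mu\les\|W_\perp\|_{H^4(I\times\R)}\les\|W_\perp\|_{L^2(I\times\R)}^{5/6}\|W_\perp\|_{H^N(I\times\R)}^{1/6}\les\eps e^{\delta s}e^{-0.83|\theta|}\,.
\end{equation}
Inserting this into \eqref{eq:L2} gives $\|W_\perp\|\les\eps e^{-|\theta|}$. As $\Pint$ has finite rank, the same bound holds for $\|\Pint W\|_{H^1_y}$. Inserting \eqref{eq:mu2} into \eqref{eq:Y} gives $\|Y\|_{H^1_y}\les\eps e^{-|\theta|}$, because $0.83+\frac15-3\delta>1$. Finally, $\|\Pb W-Y\|_{H^1_y}\les e^{-s}\mu\les\eps e^{-|\theta|}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:int}]
Lemma~\ref{lem:zero} gives $|\beta|\les e^{-(s+\theta)/10}$, which implies \eqref{eq:integ}. Hence Lemma~\ref{lem:charge} gives $\nu\le C\eps e^{-|\theta|}$. Lemma~\ref{lem:zero} and \eqref{eq:ext3} give $\xi^{1/2}|b|\les\eps+\eps_1^2$, and so $\xi^{1/2}|b|\le C\eps$. The constant $C$ does not depend on $C_*$. If we choose $C_*\ge2C$, then \eqref{eq:boot} improves by a factor of two, and by continuity it holds for all $S$. With $C_*$ now fixed we have $\eps_1\simeq\eps$. The proposition follows, and all the estimates of this section hold with $S=\infty$.
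\end{proof}

\section{Stability and asymptotics}\label{sec:main}

In this section $m$ satisfies Hypothesis~\ref{hyp:wall}, $\kappa\in\R$, and $f$ and $w_0$ are Schwartz functions. The quantities $\eps$ and $f_1$ are those of \eqref{eq:eps}.

\subsection{Asymptotic stability}
\begin{theorem}\label{thm:stab}
Assume Hypothesis~\ref{hyp:nr}. There is $\eps_0=\eps_0(m,\kappa,f)>0$ with the following property. If $\eps\le\eps_0$, then the solution of \eqref{eq:NLD} with $\psi(0)=\psi_f(0)+w_0$ exists and is smooth for all $t\ge0$. There is a continuous function $f_\infty\in L^2\cap L^\infty$ such that
\begin{gather}
|f_\infty(\xi)-f(\xi)-f_1(\xi)|\les\eps^2\la\xi\ra^{-3/5}\,,\label{eq:finf}\\
\|\psi(t)-\psi_{f_\infty}(t)\|_{L^\infty_xH^1_y}\les\eps\la t\ra^{-1/2}\,,\qquad\|\psi(t)-\psi_f(t)\|_{L^2(\R^2)}\les\eps\,.\label{eq:decay}
\end{gather}
Moreover $\|P_\perp\psi(t)\|_{L^2(\R^2)}\simeq\|P_\perp w_0\|_{L^2(\R^2)}$ for all $t\ge0$, and
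\begin{equation}\label{eq:sharp}
\liminf_{t\to\infty}\,t^{1/2}\|\psi(t)-\psi_{f_\infty}(t)\|_{L^\infty_xL^2_y}\gtrsim\|P_\perp w_0\|_{L^2(\R^2)}\,.
\end{equation}
\end{theorem}
\begin{proof}
Propositions~\ref{prop:ext} and~\ref{prop:int} give $|w|\les\eps$ for all $t\ge0$. The cutoff of Sec.~\ref{sec:pert} is therefore never active, and $\psi$ is a global solution of \eqref{eq:NLD}. In $\cI$ we have $\min(\xi,\eta)=e^{s-|\theta|}$ and $\tau\simeq e^{s+|\theta|}$, so $\|w_\perp\|_{H^1_y}\les e^{-(s-|\theta|)/2}\nu\les\eps\tau^{-1/2}$. Together with Proposition~\ref{prop:ext}, this shows that for all $t\ge0$ and $x\in\R$
\begin{equation}\label{eq:global}
\|w_\perp\|_{H^1_y}\les\eps\tau^{-1/2}\,,\qquad|b-f_1(\xi)|\les\eps^2\la\xi\ra^{-3/5}\,.
\end{equation}
In particular $\|g+v\|_{H^1_y}\les\la\xi\ra^{-1/2}$.

Let $x\le0$. In $\cI$ we then have $e^{-|\theta|}=(\xi/\eta)^{1/2}$, and so $\|u\|_{H^1_y}\les\eps\xi^{1/2}\eta^{-1}$. By \eqref{eq:b}, $|\partial_\eta b|\les\eps^2\xi^{1/2}\eta^{-2}\le\eps^2\eta^{-3/2}$. In view of \eqref{eq:bext}, the bound $|\partial_\eta b|\les\eps^2\la\eta\ra^{-3/2}$ holds for all $x\le0$. Hence $b$ converges as $\eta\to\infty$, locally uniformly in $\xi$, to a continuous function $b_\infty(\xi)$. We set $f_\infty\equiv f+b_\infty$, and \eqref{eq:finf} follows from \eqref{eq:global}. Furthermore,
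\[
|b-b_\infty|\les\eps^2\la\eta\ra^{-1/2}\quad\text{for }x\le0\,,\qquad|b-b_\infty|\les\eps^2\la\xi\ra^{-3/5}\quad\text{for all }x\,.
\]
Since $\eta\ge t$ when $x\le0$ and $\xi\ge t$ when $x\ge0$, we get $|b-b_\infty|\les\eps^2\la t\ra^{-1/2}$. Now $\psi-\psi_{f_\infty}=w_\perp+(b-b_\infty)\Phi_0$, so the first bound in \eqref{eq:decay} follows. By dominated convergence in $\xi$ we also have
\begin{equation}\label{eq:P0}
\|P_0\psi(t)-\psi_{f_\infty}(t)\|_{L^2(\R^2)}\to0\,.
\end{equation}

Next, apply \eqref{eq:current} to $w_\perp$. Since $F=\kappa q\sigma_1(w_\perp+(f+b)\Phi_0)$ and $q$ is real,
\[
\big|(\partial_t+\partial_x)\|u\|^2+(\partial_t-\partial_x)\|v_\perp\|^2\big|=2\big|\kappa\im\la u,q(f+b)\phi_0\ra\big|\le C_2\la\xi\ra^{-11/10}\|u\|^2\,.
\]
Let $p_\pm(\xi)\equiv\exp\big(\pm C_2\int_0^\xi\la\xi'\ra^{-11/10}d\xi'\big)\simeq1$. Then $\int p_+\|w_\perp\|^2dx$ is non-decreasing in $t$, and $\int p_-\|w_\perp\|^2dx$ is non-increasing. Thus $\|w_\perp(t)\|_{L^2(\R^2)}\simeq\|P_\perp w_0\|_{L^2(\R^2)}$. With \eqref{eq:global}, this gives the second bound in \eqref{eq:decay}. By \eqref{eq:ext2},
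\begin{equation}\label{eq:L2ext}
\|w_\perp(t)\|_{L^2(\cE_t\times\R)}\les\eps\la t\ra^{-1}\,.
\end{equation}
So $\|w_\perp(t)\|^2_{L^2(\R^2)}\le2t\|w_\perp(t)\|^2_{L^\infty_xL^2_y}+o(1)$, which proves \eqref{eq:sharp}.
\end{proof}

\subsection{Modified scattering}
The internal modes are governed by the {\em resonant system}
\begin{equation}\label{eq:res}
i\partial_sc_j=\sum_{\bk\in J^3:\ \omega_\bk=\omega_j}\Gamma_{j\bk}\,c^\bk\,,\qquad j\in J\,.
\end{equation}
The sum $\sum_{\omega_\bk=\omega_j}\Gamma_{j\bk}\overline{c_j}c^\bk$, taken over $j$ and $\bk$, is the mean over $\rho$ of $\kappa\int(H^*\sigma_1H)^2dy$, where $H=\sum_je^{-i\omega_j\rho}c_j\Phi_j$. It is therefore real. Hence \eqref{eq:res} conserves $|c|$ and defines a global flow $\Theta_s$ on $\C^J$.

\begin{theorem}\label{thm:scatt}
In the setting of Theorem~\ref{thm:stab}, there are $\psi_+\in\Pb L^2(\R^2;\C^2)$ and a measurable family of solutions $c(\cdot,\theta)$ of \eqref{eq:res}, with $|c(s,\theta)|\les\eps e^{-|\theta|}$, such that
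\[
\lim_{t\to\infty}\big\|\psi(t)-\psi_{f_\infty}(t)-\psi_{\rm int}(t)-e^{-itD}\psi_+\big\|_{L^2(\R^2)}=0\,,
\]
where
\[
\psi_{\rm int}(t,x,y)\equiv\mathbf 1_{|x|<t}\ \rho^{-1/2}e^{\theta\sigma_3/2}\sum_{j\in J}e^{-i\omega_j\rho}\,c_j(\log\rho,\theta)\,\Phi_j(y)\,.
\]
\end{theorem}
\begin{rmk}
If $n=0$, as for $m=\tanh y$, the radiation scatters linearly. If $n=1$, as for $m=2\tanh y$, then $\Phi_1^\top\sigma_1\Phi_{-1}=0$ and \eqref{eq:res} can be solved explicitly:
\[
c_{\pm1}(s)=c_{\pm1}(0)\,e^{\mp i\gamma(|c_1(0)|^2-|c_{-1}(0)|^2)s}\,,\qquad\gamma\equiv\kappa\int_\R(\Phi_1^\top\sigma_1\Phi_1)^2\,dy\,.
\]
This is a logarithmic phase correction, as in \cite{CL}. These two walls have the same edge index, so the dependence of the dynamics on the shape of the wall, observed in \cite{EKS}, appears here in the form of the nonlinear asymptotics.
\end{rmk}
\begin{proof}
{\em Step 1: The internal modes.} Fix $\theta$. In this step constants may depend on $\theta$, except for those denoted by $C$. Let $\zeta(s)\equiv|\beta|+z+e^{-s/2}$. By Lemma~\ref{lem:zero} and \eqref{eq:z}, $\int_\sigma^\infty\zeta\,ds\les e^{-\sigma/10}$.

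Put $d_j\equiv e^{i\omega_je^s}\la\Phi_j,\tW\ra$, so that $|d|\le C\eps e^{-|\theta|}$. By \eqref{eq:tW} and \eqref{eq:errors}, we have $|\partial_sd|\les1$ and
\[
i\partial_sd_j=\sum_{\bk\in J^3}\Gamma_{j\bk}\,e^{i(\omega_j-\omega_\bk)e^s}d^\bk+O(\zeta)\,.
\]
It follows that
\[
\widetilde d_j\equiv d_j+e^{-s}\sum_{\omega_\bk\ne\omega_j}\frac{\Gamma_{j\bk}}{\omega_j-\omega_\bk}\,e^{i(\omega_j-\omega_\bk)e^s}d^\bk
\]
solves \eqref{eq:res} up to an error $O(\zeta)$. On the invariant ball $|c|\le C\eps$, the map $\Theta_s$ has Lipschitz constant at most $e^{C\eps^2|s|}$. Hence $|\partial_s(\Theta_{-s}\widetilde d(s))|\les e^{C\eps^2s}\zeta(s)$. For small $\eps$, the function $\Theta_{-s}\widetilde d(s)$ therefore converges to a limit $c_*(\theta)$ at the rate $e^{(C\eps^2-1/10)s}$. With $c(s,\theta)\equiv\Theta_sc_*(\theta)$ we obtain
\[
|\widetilde d(s)-c(s,\theta)|\les e^{(2C\eps^2-1/10)s}\to0\,.
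\]
In particular $|c|=\lim|d|\le C\eps e^{-|\theta|}$. The function $c_*$ is measurable, being a pointwise limit of continuous functions.

{\em Step 2: Convergence in $L^2$.} By Lemma~\ref{lem:str} applied to \eqref{eq:Yeq}, for each $\theta$ the function $e^{i\rho\Dy}Y$ converges in $H^1_y$ to a limit $Y_\infty(\theta)$, and $\|Y_\infty(\theta)\|\les\eps e^{-|\theta|}$. Consider
\[
H\equiv\mathbf 1_\cI W_\perp-\sum_{j\in J}e^{-i\omega_j\rho}c_j\Phi_j-e^{-i\rho\Dy}Y_\infty\,.
\]
We have $\|H(s,\theta)\|\les\eps e^{-|\theta|}$, and $\|H(s,\theta)\|\to0$ as $s\to\infty$ for each $\theta$. By \eqref{eq:T} and dominated convergence, $\cT H(t)\to0$ in $L^2(\R^2)$. Together with \eqref{eq:P0} and \eqref{eq:L2ext}, this proves the theorem with $\cT(e^{-i\rho\Dy}Y_\infty)$ in place of $e^{-itD}\psi_+$.

{\em Step 3: The bulk term is a free wave.} We claim that $e^{itD}\cT(e^{-i\rho\Dy}Y_\infty)(t)$ converges in $L^2(\R^2)$ for every $Y_\infty\in L^2(\R_\theta;\Pb L^2_y)$. The limit is then the required $\psi_+$. By \eqref{eq:T} and density, we may assume that $Y_\infty\in C_c^\infty(\R_\theta;\Pb H^2_y)$. Put $H^0\equiv e^{-i\rho\Dy}Y_\infty$ and $H^1\equiv H^0-e^{-s}K\partial_\theta H^0$. By \eqref{eq:K},
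\[
(i\partial_s+i\sigma_3\partial_\theta-e^s\Dy)H^1=ie^{-s}\big(K\partial_\theta H^0-\sigma_3K\partial_\theta^2H^0\big)\,.
\]
On the support of $Y_\infty$ we have $\rho\simeq t$. So \eqref{eq:conf} and \eqref{eq:T} show that $\|\cL\cT H^1(t)\|_{L^2(\R^2)}=O(t^{-2})$ and $\|\cT(H^1-H^0)(t)\|_{L^2(\R^2)}=O(t^{-1})$. The first bound is integrable, so $e^{itD}\cT H^1(t)$ converges, and the claim follows from the second.
\end{proof}

\subsection{Resonant walls}
\begin{theorem}\label{thm:res}
Without Hypothesis~\ref{hyp:nr}, there are $\eps_0,c_0>0$, depending on $m$, $\kappa$ and $f$, such that the following holds. If $\eps\le\eps_0$, then the solution exists for $0\le t\le\exp(c_0\eps^{-4})$, and on this interval
\[
\|\psi(t)-\psi_f(t)\|_{L^\infty(\R^2)}\les\eps\,,\qquad\|P_\perp\psi(t)\|_{L^\infty_xH^1_y}\les\eps\la t\ra^{-1/2}\,.
\]
\end{theorem}
\begin{proof}
Only Lemma~\ref{lem:zero} has to be replaced. The computation leading to \eqref{eq:beta} gives $|\partial_-\beta|\les\nu^2|\beta|+\nu^3$. Integrating as before, we get $|\beta-\beta_*|\les\eps_1^2\xi^{-1}+\eps_1^3$. Thus $\xi^{1/2}|b|\les\eps$ and $|\beta|\les\xi^{-1}+\eps_1^3$. The integral in \eqref{eq:integ} is then $O(1+\eps_1^4S)$, so the continuity argument closes for $S\le\eps_1^{-4}$. Since $e^s\le t$, the sets $\cE$ and $\cI_S$ cover $\{0\le t\le e^S\}$. The stated bounds follow as in \eqref{eq:global}.
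\end{proof}

\section{Strichartz bounds}\label{sec:str}
The following consequence of \eqref{eq:disp} is standard. We include the proof in order to keep track of the derivatives.
\begin{lemma}\label{lem:str}
Let $i\partial_\rho Y=\Dy Y+\Pb(h_1+h_2)$ on an interval with left endpoint $\rho_0$, and let $Y(\rho_0)=\Pb Y(\rho_0)$. Then, with a constant independent of the interval,
\[
\|Y\|_{L^\infty_\rho H^1_y}+\|Y\|_{L^5_\rho L^\infty_y}\les\|Y(\rho_0)\|_{H^1_y}+\|h_1\|_{L^{5/4}_\rho W^{2,1}_y}+\|h_2\|_{L^1_\rho H^1_y}\,.
\]
If the interval is $[\rho_0,\infty)$ and the right-hand side is finite, then $e^{i\rho\Dy}Y(\rho)$ converges in $H^1_y$ as $\rho\to\infty$.
\end{lemma}
\begin{proof}
Let $T(\rho)\equiv e^{-i\rho\Dy}\la\Dy\ra^{-1}\Pb$. By \eqref{eq:disp}, $\|T(\rho)T(\rho')^*\|_{L^1\to L^\infty}\les\la\rho-\rho'\ra^{-1/2}$, and $\la\cdot\ra^{-1/2}\in L^{5/2}$. By Young's inequality, the map $h\mapsto\int T(\rho)T(\rho')^*h(\rho')\,d\rho'$ is bounded from $L^{5/4}_\rho L^1_y$ to $L^5_\rho L^\infty_y$. The same is true if the integral is restricted to $\rho'<\rho$. The $TT^*$ argument then gives
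\[
\Big\|\int T(\rho)^*h(\rho)\,d\rho\Big\|\les\|h\|_{L^{5/4}_\rho L^1_y}\,,\qquad\|T(\rho)\varphi\|_{L^5_\rho L^\infty_y}\les\|\varphi\|\,.
\]
In Duhamel's formula we apply these bounds with $h=\la\Dy\ra^2h_1$, and with $\varphi$ equal to $\la\Dy\ra e^{i\rho_0\Dy}Y(\rho_0)$ or $\la\Dy\ra e^{i\rho'\Dy}h_2(\rho')$, using Minkowski's inequality in $\rho'$ for the last. Since $\la\Dy\ra^2=1+\Dy^2$ is a second-order differential operator with bounded coefficients, $\|\la\Dy\ra^2h_1\|_{L^1_y}\les\|h_1\|_{W^{2,1}_y}$. This proves the estimate. The same bounds for the tails of the Duhamel integral show that $e^{i\rho\Dy}Y(\rho)$ is Cauchy in $H^1_y$.
\end{proof}

\end{document}
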